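# The Landau state and the selection of domain patterns in thin-film micromagnetics

Claude

*Autonomous unpublished manuscript*

**Abstract.** In a soft ferromagnetic film the magnetization tries to follow the edge, which forces singularities. Small films form two boundary vortices. For larger films, van den Berg's classical construction predicts Néel walls around one interior vortex, arranged according to the distance from the edge. We test this prediction on the full three-dimensional micromagnetic energy of a convex polygonal film, up to the size at which walls and vortices have comparable cost. For the square, and for all regular polygons with more sides, we prove that in an explicit range of sizes the ground states converge to van den Berg's pattern (the Landau state), with one vortex at the center. We also find the sharp energy. If no circle touches all sides of the polygon, as for any non-square rectangle, we prove that this pattern is never the limit of ground states in our regime. The proofs rest on an energy bound along limiting characteristics, a calibration for trees of such curves, and an instability of wall junctions.

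## 1 Introduction

This paper asks which domain pattern a soft ferromagnetic film selects as its ground state. Ignat and Kurzke [IK] answered the question for small films: there are no walls, and the topological obstruction created by the edge is carried by two boundary vortices. In larger films one observes domains separated by Néel walls, circulating around an interior vortex. Van den Berg [vdB] proposed that the magnetization is then the rotated gradient of the distance to the edge. In a rectangle this is the familiar Landau pattern. We show, among other things, that his rule is correct for square films of suitable size and fails for the other rectangles.

The sample is $\boldsymbol\omega=\ell\Omega\times(0,t)$, where $\Omega\subset\mathbb R^2$ is a bounded open convex polygon. As in [IK], a magnetization $\mathbf m:\boldsymbol\omega\to\mathbb S^2$ has the energy
$$E^{3D}(\mathbf m)=A^2\int_{\boldsymbol\omega}|\boldsymbol\nabla\mathbf m|^2+\int_{\mathbb R^3}|\boldsymbol\nabla U|^2,\qquad \boldsymbol\Delta U=\boldsymbol\nabla\cdot(\mathbf m\mathbb 1_{\boldsymbol\omega}),$$
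where $A$ is the exchange length. No boundary condition, symmetry or independence of $x_3$ is imposed.

### 1.1 A thin film regime

**Rescaling.** Put
$$h=\frac t\ell,\qquad \eta=\frac A\ell,\qquad \delta=\frac{\eta^2}{h},\qquad \Lambda=|\log\delta|.$$
The length $\delta$ is the core size of a Néel wall. We measure lengths in units of $\ell$ and energy in units of $\pi t^2\ell/(2\Lambda)$. With $\boldsymbol\Omega_h=\Omega\times(0,h)$, the energy of $\mathbf m_h\in H^1(\boldsymbol\Omega_h;\mathbb S^2)$ becomes
$$E_h(\mathbf m_h)=\frac{2\Lambda}{\pi}\Big(\frac\delta h\int_{\boldsymbol\Omega_h}|\boldsymbol\nabla\mathbf m_h|^2+\frac1{h^2}\int_{\mathbb R^3}|\boldsymbol\nabla U_h|^2\Big),$$
where $U_h\in\dot H^1(\mathbb R^3)$ is defined by
$$\int_{\mathbb R^3}\boldsymbol\nabla U_h\cdot\boldsymbol\nabla Z=\int_{\boldsymbol\Omega_h}\mathbf m_h\cdot\boldsymbol\nabla Z\qquad\text{for all }Z\in\dot H^1(\mathbb R^3).\tag{1.1}$$
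In these units a Néel wall of angle $2\theta$ costs $(1-\cos\theta)^2$ per unit length, and an interior vortex costs
$$\lambda_h=4\delta\Lambda|\log\eta|=\frac{4A^2}{t\ell}\,\log\frac{t\ell}{A^2}\,\log\frac\ell A .$$

**Notation.** Bold symbols are three-dimensional. We write $x^\perp=(-x_2,x_1)$, $d=\operatorname{dist}(\cdot,\partial\Omega)$ in $\overline\Omega$, and $\rho=\max d$. The $x_3$-average of $\mathbf m_h$ is $\bar{\mathbf m}_h=(\bar m_h,\bar m_{h,3})$. The exchange and stray field energy densities, integrated in $x_3$, define measures $\varkappa_h$ and $\mu_h$ on $\mathbb R^2$, so that $E_h=\varkappa_h(\mathbb R^2)+\mu_h(\mathbb R^2)$. We write $\mathbf m_h\to m$ if $\frac1h\int_{\boldsymbol\Omega_h}|\mathbf m_h-(m,0)|^2\to0$.

**Regime.** Throughout the paper,
$$h\to0,\qquad\delta\to0,\qquad\delta\Lambda\log|\log h|\to0,\qquad\lambda_h\to\lambda\in(0,\infty].\tag{1.2}$$
The third condition makes boundary vortices negligible, and it is automatic if $\lambda<\infty$. For finite $\lambda$ we have $\eta^2\approx\lambda h/(2|\log h|\log|\log h|)$. Smaller $\lambda$ means a larger film. From (1.2) we get $\delta\ge|\log h|^{-2}$ for small $h$, and hence
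$$\Lambda=o(|\log\eta|),\qquad h+\eta=o(\delta^k)\quad\text{for every }k.\tag{1.3}$$

Our first result shows that limit configurations solve the eikonal equation, whatever the number of vortices.

**Theorem 1.** *If $\limsup E_h(\mathbf m_h)<\infty$, then for a subsequence $\mathbf m_h\to\nabla^\perp\psi$, where $\psi$ is Lipschitz, $|\nabla\psi|=1$ a.e. in $\Omega$, and $\psi=0$ on $\partial\Omega$.*

The eikonal problem has infinitely many solutions. Van den Berg's rule is the choice $\psi=\pm d$.

### 1.2 Wall patterns

**Definition 2.** A *wall pattern* consists of two things. The first is a function $\psi\in C(\overline\Omega)$ that vanishes on $\partial\Omega$ and is affine with $|\nabla\psi|=1$ on each piece of a finite polygonal partition. The second is a unit tangent $\tau$ for each *wall*, that is, for each edge across which $\nabla\psi$ jumps.

On the two sides of a wall $e$, the gradient makes angles $\pm\theta_e$ with $\tau$, where $\theta_e\in(0,\pi)$ and $\cos\theta_e=\partial_\tau\psi$. The wall turns the gradient by $2\theta_e$ through the direction $\tau$. The *degree* of an interior vertex is the total signed turning along a small counterclockwise circle, divided by $2\pi$. The *wall energy* is
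$$\mathcal W=\sum_e|e|\,(1-\cos\theta_e)^2 .$$

**Theorem 3.** *Suppose that a wall pattern has $N\in\{0,1\}$ interior vertices of degree $1$ and that all others have degree $0$. Then there are $\mathbf m_h\to\nabla^\perp\psi$ with $\limsup E_h(\mathbf m_h)\le\mathcal W+N\lambda$, where $0\cdot\infty=0$.*

**Van den Berg's pattern.** For $\psi=d$ we call the walls *ridges* and the interior vertices *junctions*. The ridges are traced by the corners of the shrinking polygons $\{d\ge s\}$, with a final flat segment if $\{d=\rho\}$ is not a point. They form a tree. We call $\Omega$ *tangential* if some circle touches all its sides; equivalently, there is only one junction.

Fix a junction $p$ with $d(p)=\rho$ and orient all ridges towards $p$. Then $2\theta_e\le\pi$ is the angle between the normals of the two nearest sides, and
$$\sum_{e\text{ incoming}}\theta_e=\theta_{\rm outgoing}\ \text{ at each junction other than }p,\qquad\sum_{e\text{ incoming}}\theta_e=\pi\ \text{ at }p.\tag{1.4}$$
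So $p$ has degree $1$ and the other junctions have degree $0$. Let $W_\Omega$ denote the wall energy of this pattern.

Now reverse the ridges along a path from a corner to $p$. All degrees become zero. Since $(1+\partial_\tau d)^2-(1-\partial_\tau d)^2=4\partial_\tau d$, this *vortex-free* version has wall energy $W_\Omega+4\rho$.

### 1.3 Ground states

Minimizers of $E_h$ exist by the direct method. For regular polygons we identify them.

**Theorem 4 (the Landau state).** *Let $\Omega$ be a regular polygon with $n\ge4$ sides, center $0$ and $\rho=1$. Let $S$ be the union of the segments joining the corners to $0$. Then*
$$W_\Omega=\frac{n\,(1-\cos\frac\pi n)^2}{\cos\frac\pi n}<\frac12,$$
*and the following holds.*

*(i) If $W_\Omega<\lambda<2-W_\Omega$, then $\min E_h\to\lambda+W_\Omega$. Every sequence with $E_h(\mathbf m_h)\to\lambda+W_\Omega$ satisfies, after a suitable choice of signs,*
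$$\pm\mathbf m_h\to\nabla^\perp d,\qquad\mu_h\rightharpoonup\big(1-\cos\tfrac\pi n\big)^2\,\mathcal H^1\llcorner S.$$
*Moreover, $\varkappa_h$ converges to a point mass $\lambda$ at $0$, which is the energy of exactly one vortex.*

*(ii) If $\lambda>4$, minimizers have no interior vortex: $\det\nabla\bar m_h\to0$ in $\mathcal D'(\Omega)$.*

For the square, $W_\Omega=6\sqrt2-8\approx0.485$. In this case the passage from vortex-free ground states to the Landau state takes place between $\lambda=4$ and $\lambda=10-6\sqrt2$.

For most shapes, however, van den Berg's rule fails.

**Theorem 5 (non-selection).** *Let $\Omega$ be any convex polygon.*

*(i) If $\mathbf m_h\to\pm\nabla^\perp d$, then $\liminf E_h(\mathbf m_h)\ge W_\Omega+\min\{\lambda,4\rho\}$, and this bound is attained.*

*(ii) There is $c_0=c_0(\Omega)>0$ such that $\limsup\,\min E_h\le W_\Omega+4\rho-c_0$. If $\Omega$ is not tangential, then also $\limsup\,\min E_h\le W_\Omega+\lambda-c_0$.*

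*Consequently, no subsequence of minimizers converges to $\pm\nabla^\perp d$ if $\Omega$ is not tangential, whatever the value of $\lambda\in(0,\infty]$. The same is true for every convex polygon if $\lambda>4\rho-c_0$.*

**Remark 6.** The range of $\lambda$ in Theorem 4(i) is not claimed to be optimal. We do not identify the limit pattern in the situation of Theorem 5. Nor do we treat curved edges, the remaining cases for tangential polygons, or still larger films ($\lambda=0$), where cross-tie walls [ARS] are expected.

### Outline of the paper

Section 2 discusses earlier work. Section 3 replaces the magnetization by a unit-length planar field away from finitely many vortices. Section 4 develops the lower bound along characteristics and proves Theorem 1. Sections 5, 6 and 7 prove Theorems 3, 4 and 5.

## 2 Related models. Néel walls and characteristics

We order the regimes by increasing sample size, as in [IK, Section 2]. Films with $\eta^2\gtrsim h$ have no walls. They were analyzed by Kohn and Slastikov [KS], Ignat and Kurzke [IK] and Moser [Mo]; see [AK, CCK] for recent work on their boundary vortices. For $\eta^2\ll h$, Néel walls appear. Ignat and Otto [IO2] proved compactness near the Landau state under a tangential boundary condition. Ignat and Knüpfer [IKn] found the energy scaling for circular films in the range $\lambda=\infty$ of (1.2), using a $360^\circ$ wall to avoid the vortex. Our vortex-free pattern is a variant of their idea.

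For very large films, DeSimone, Kohn, Müller and Otto [DKMO1] derived a convex model. It determines the magnetic charges but not the domain pattern. The selection of the pattern by the wall energy was left open; see [DKMO2]. The question is recalled by Székelyhidi and Ziener [SZ], who construct wall-free flux-closure states in bulk bodies.

In related two-dimensional models with cubic wall energies, several results favor the distance function [JK, ALR, Ma]. The counterexamples we know concern nonconvex domains [IM]. The Néel wall energy is quartic in the angle, and this is what drives Theorem 5. To our knowledge, Theorem 4 is the first derivation of a pattern with Néel walls as the ground state of the three-dimensional energy of an isotropic film.

Three ingredients are borrowed.

- DeSimone, Knüpfer and Otto [DKO] and Ignat and Otto [IO1] test the magnetic charge with the indicator of one side of an integral curve of $m^\perp$, and combine this with a logarithmic interpolation inequality. They obtain the optimality of a single wall and compactness for $\mathbb S^1$-valued maps. Lemma 8 is a localized form of their argument.
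- The grid approximation in Lemma 7 follows [IO2, CIM].
- The calibration in Section 6 is in the spirit of those used for Steiner trees [LM, MM].

What is new is the global analysis of the limiting curves in the presence of a vortex and a free edge, the solution of the resulting optimization problem, and the instability of junctions.

## 3 Reduction to unit-length fields

In this section and the next we fix a sequence with $E_h(\mathbf m_h)\le C$. Thus
$$\frac1h\int_{\boldsymbol\Omega_h}|\boldsymbol\nabla\mathbf m_h|^2\le\frac C{\delta\Lambda},\qquad\int_{\mathbb R^3}|\boldsymbol\nabla U_h|^2\le\frac{Ch^2}\Lambda.\tag{3.1}$$
Passing to a subsequence, we assume that $\mu_h\rightharpoonup\mu$ and $\varkappa_h\rightharpoonup\varkappa$ as measures, and that $\bar m_h\mathbb 1_\Omega\rightharpoonup m$ in $L^2$. Set $M=\mu(\mathbb R^2)$.

Test (1.1) with $\zeta(x)$ times a fixed cut-off in $x_3$. This gives $|\int_\Omega\bar m_h\cdot\nabla\zeta|\le C_\zeta/\sqrt\Lambda$. Hence $m=\nabla^\perp\psi$, where $\psi$ is $1$-Lipschitz on $\mathbb R^2$ and vanishes outside $\Omega$. In particular $|\psi|\le d$.

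**Lemma 7.** *For a further subsequence there is a finite set $\Sigma\subset\Omega$ with $\varkappa(\{p\})\ge\lambda$ for all $p\in\Sigma$, and the following holds. There are open sets $O_h\subset\Omega$, which eventually contain each compact subset of $\Omega\setminus\Sigma$, and smooth maps $v_h:O_h\to\mathbb S^1$ such that*
$$\int_{O_h}|\nabla v_h|^2\le\frac C{\delta\Lambda},\qquad\int_{O_h}|v_h-\bar m_h|^2\le C\delta^3.\tag{3.2}$$
*Moreover, $\det\nabla\bar m_h\to0$ in $\mathcal D'(\Omega\setminus\Sigma)$.*

In particular, $\Sigma=\emptyset$ if $\lambda=\infty$, and along this subsequence
$$\liminf E_h(\mathbf m_h)\ge\lambda\,\#\Sigma+M.\tag{3.3}$$

**Proof.** *Step 1: a Ginzburg–Landau bound.* Extend $\bar m_{h,3}$ to $g\in H^1(\mathbb R^2)$ by an operator that is bounded in both $L^2$ and $H^1$. Test (1.1) with $Z=g(x)(h-|x_3-h|)_+$. By (3.1),
$$h\|\bar m_{h,3}\|_2^2\le Ch^2\delta^{-1/2}+Ch\big(h^{1/2}\|\bar m_{h,3}\|_2+h^{3/2}\delta^{-1/2}\big).$$
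Hence $\|\bar m_{h,3}\|_2^2\le Ch\delta^{-1/2}$. Poincaré's inequality in $x_3$ gives $\int_\Omega(1-|\bar{\mathbf m}_h|^2)\le Ch^2/\delta$.

Write $u=\bar m_h$, $\varepsilon=\eta/\delta$ and $e(u)=|\nabla u|^2+\varepsilon^{-2}(1-|u|^2)^2$. We have shown that
$$\varepsilon^{-2}\int_\Omega(1-|u|^2)^2\le C\delta^{1/2},\qquad\int_\Omega e(u)\le\frac C{\delta\Lambda}.$$

*Step 2: the vortices.* By Fubini's theorem there is a square grid of mesh $s=\delta^2$ such that the integral of $e(u)$ over the grid lines in $\Omega$ is at most $C/(s\delta\Lambda)$. We consider only the cells contained in $\Omega$. If $|u|\le\frac12$ somewhere on an edge of a cell, then the integral over this edge is at least $c/\varepsilon$. By (1.3) this is impossible. Call a cell *bad* if $u$ has nonzero degree on its boundary.

We use the lower bound of Jerrard [J] and Sandier [S] in the following form. Let $G$ be a square, $0<\varepsilon<r$ and $u\in H^1(G;\mathbb R^2)$. If $|u|\ge\frac12$ within distance $r$ of $\partial G$, and $u$ has nonzero degree on $\partial G$, then $\int_Ge(u)\ge2\pi\log(r/\varepsilon)-C$ with a universal constant $C$.

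Extend $u$ from a bad cell $Q$ to the concentric square of side $(1+\delta)s$, constant along rays from the center. This adds at most $C\delta s\int_{\partial Q}e(u)\le C$ to the energy. By Step 1 and (1.3),
$$\int_Q|\nabla u|^2\ge(2\pi-o(1))|\log\eta|,\qquad\text{so}\qquad\varkappa_h(Q)\ge(1-o(1))\lambda_h.$$
The number of bad cells is therefore bounded. For a subsequence they converge to points, and we let $\Sigma$ be the set of limit points in $\Omega$.

*Step 3: the other cells.* On the boundary of any other cell $Q$, write $u/|u|=e^{i\phi}$. Extend $\phi$ harmonically and put $v=e^{i\phi}$. Then
$$\int_Q|\nabla v|^2\le Cs\int_{\partial Q}e(u),\qquad\int_Q|u-v|^2\le Cs^2\int_Q|\nabla(u-v)|^2+Cs\varepsilon^2\int_{\partial Q}e(u).$$
Summing gives (3.2) for $v$. Smooth $\mathbb S^1$-valued maps are locally dense in $H^1$ in two dimensions, so we obtain $v_h$ on a slightly smaller open set.

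Finally, $\det\nabla v_h=0$. Integration by parts gives, for $\zeta\in C_c^\infty(\Omega\setminus\Sigma)$,
$$\Big|\int\zeta\det\nabla u\Big|\le C_\zeta\|u-v_h\|_2\big(\|\nabla u\|_2+\|\nabla v_h\|_2\big)\le C_\zeta\delta.\qquad\square$$

## 4 Characteristics. Proof of Theorem 1

Let $X_h=-v_h^\perp$. This is a smooth unit field, and it converges weakly to $\nabla\psi$ locally in $\Omega\setminus\Sigma$.

Given $x\in\Omega\setminus\Sigma$, let $\gamma_h$ be the orbit of $X_h$ with $\gamma_h(0)=x$, stopped if it leaves $O_h$. A subsequence converges locally uniformly to a $1$-Lipschitz curve $\gamma$. We restrict $\gamma$ to the maximal interval around $0$ on which it stays in $\Omega\setminus\Sigma$, and call it a *limit orbit*.

For $L>0$ and $|z|\le L$ set
$$J(L,z)=\frac{(L-z)^2}L.$$
This function is nondecreasing in $L$. It satisfies
$$J(L,z)\ge k(2-k)L-2kz\qquad\text{for all }k\in\mathbb R,\tag{4.1}$$
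with equality only if $z=(1-k)L$.

**Lemma 8.** *Let $\gamma$ be a limit orbit.*

*(a) If $D$ is a Jordan domain with $\overline D\subset\Omega\setminus\Sigma$, then $\gamma$ does not stay in a compact subset of $D$ during an unbounded time interval.*

*(b) Let $G\subset\Omega\setminus\Sigma$ be open and convex, with $\gamma(s_0)\in G$. For $0<r<1$, let $D_r$ be the dilate of $G$ by the factor $r$ about $\gamma(s_0)$. Let $(s_-,s_+)$ be the component of $\gamma^{-1}(D_r)$ containing $s_0$. Then, for all but countably many $r$,*
$$\mu(\overline{D_r})\ge J\big(s_+-s_-,\ \psi(\gamma(s_+))-\psi(\gamma(s_-))\big).$$

**Proof.** *Step 1: the charge on one side of an orbit.* Let $D$ be as in (a). Since $X_h$ has no zero in $\overline D$, the Poincaré–Bendixson theorem shows that every orbit through a point of $D$ leaves $D$ in both time directions. The piece $\Gamma_h$ between the two exits is a simple curve that cuts $D$ in two. Let $\chi_h$ be the indicator of the part on its left. Then $\nabla\chi_h=v_h\,\mathcal H^1\llcorner\Gamma_h$ in $D$.

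Fix $\phi\in C_c^\infty(D;[0,1])$; constants may now depend on $\phi$ and $D$. The total variation $B$ of $f=\phi\chi_h$ satisfies $B\le\int_{\Gamma_h}\phi\,ds+C$, and
$$-\int f\,\nabla\cdot v_h=\int_{\Gamma_h}\phi\,ds+\int\chi_h\,v_h\cdot\nabla\phi.\tag{4.2}$$

Let $g$ be the mollification of $f$ at scale $\delta$. Then $\|f-g\|_2^2\le C\delta B$ and $\|\nabla g\|_2^2\le CB/\delta$. Define $Z=g(x)$ for $0\le x_3\le h$, and extend $Z$ harmonically to the two remaining half-spaces. By (3.2) and (1.1),
$$-\int f\,\nabla\cdot v_h=\frac1h\int_{\mathbb R^3}\boldsymbol\nabla U_h\cdot\boldsymbol\nabla Z+O\big(\sqrt{B/\Lambda}\big).\tag{4.3}$$
The standard formula for the $\dot H^{1/2}$ norm gives
$$\int_{\mathbb R^3}|\boldsymbol\nabla Z|^2=h\|\nabla g\|_2^2+\frac1{2\pi}\int_{\mathbb R^2}\frac{\|g(\cdot+z)-g\|_2^2}{|z|^3}\,dz.$$
The numerator is at most $CB|z|^2/\delta$. It is also at most $I(z):=\|f(\cdot+z)-f\|_2^2\le\min\{B|z|,C\}$. Therefore
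$$\int_{\mathbb R^3}|\boldsymbol\nabla Z|^2\le\frac1{2\pi}\int_{\delta<|z|<1}\frac{I(z)}{|z|^3}\,dz+C(B+1)\le C(B+1)\Lambda.\tag{4.4}$$

Combining (3.1) with (4.2)–(4.4) gives $B\le C+C\sqrt{B+1}$. So the length of $\Gamma_h$ inside any fixed compact subset of $D$ is bounded uniformly in $h$. This proves (a).

*Step 2: the sharp constant.* The times $s_\pm$ are finite by (a), and they are monotone in $r$. Let $r$ be a continuity point of both, and take $D=D_r$. Then the exit times of $\gamma_h$ from $D$ converge to $s_\pm$. Thus the length $T_h$ of the piece $\Gamma_h$ through $\gamma_h(s_0)$ tends to $T=s_+-s_-$.

For small $|z|$ we have $I(z)\le\int_{\Gamma_h}|z\cdot v_h|\,ds+C|z|^{3/2}$. Since $\int_0^{2\pi}|\cos\alpha|\,d\alpha=4$, (4.4) yields
$$\int_{\mathbb R^3}|\boldsymbol\nabla Z|^2\le\frac{2\Lambda}\pi T_h+C.$$
By the decay of the Poisson kernel, the integral of $|\boldsymbol\nabla Z|^2$ outside $\overline D\times\mathbb R$ is bounded. So the right side of (4.3) is at most $(\mu_h(\overline D)\,T_h)^{1/2}+o(1)$.

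Since $m=\nabla^\perp\psi$, we also have
$$\int_{\Gamma_h}\phi\,\partial_s\psi\,ds+\int\chi_h\,m\cdot\nabla\phi=0.$$
(This is clear for smooth $\psi$ and follows in general by mollification.) Subtract it from (4.2). The functions $\chi_h$ are precompact in $L^2$, so $\int\chi_h(v_h-m)\cdot\nabla\phi\to0$. In the limit,
$$\int_{s_-}^{s_+}\phi(\gamma)\big(1-(\psi\circ\gamma)'\big)\,ds\le\big(\mu(\overline D)\,T\big)^{1/2}.$$
Letting $\phi\uparrow\mathbb 1_D$ proves (b). $\square$

We now pass to a notion that depends only on the pair $(\mu,\psi)$. Let
$$\Theta(x)=\limsup_{r\to0}\frac{\mu(\overline{B_r}(x))}{2r}.$$
By [AFP, Theorem 2.56], $\mu(G)\ge\int_G\Theta\,d\mathcal H^1$ for every Borel set $G$.

**Definition 9.** A *characteristic* is a Lipschitz curve $\gamma$ in $\overline\Omega$, defined on a compact interval, such that
$$\Theta(\gamma)\ge\Big(1-\frac{(\psi\circ\gamma)'}{|\gamma'|}\Big)^2\qquad\text{a.e. on }\{\gamma'\ne0\}.\tag{4.5}$$
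An *arc* is a point or an injective characteristic parametrized by length. We write $x\rightsquigarrow y$ if there is a characteristic from $x$ to $y$. If a set appears on either side of $\rightsquigarrow$, we mean some point of that set.

The relation $\rightsquigarrow$ is transitive. Replacing $\mathbf m_h$ by $-\mathbf m_h$ changes the sign of $\psi$ and reverses all characteristics.

For an arc $\gamma$ of length $L>0$ from $x$ to $y$, the Cauchy–Schwarz inequality gives
$$\mu\big(\gamma\setminus\{x,y\}\big)\ge\int_0^L\big(1-(\psi\circ\gamma)'\big)^2ds\ge J\big(L,\psi(y)-\psi(x)\big).\tag{4.6}$$
We call the left side the *cost* of the arc. By (4.1) with $k=1$,
$$L\le M+2\big(\psi(y)-\psi(x)\big).\tag{4.7}$$

**Lemma 10.** *(i) Compact pieces of limit orbits are characteristics.*

*(ii) Every characteristic from $x$ to $y$ contains an arc from $x$ to $y$.*

*(iii) The relation $\rightsquigarrow$ is closed in $\overline\Omega\times\overline\Omega$.*

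**Proof.** (i) Let $\gamma$ and $\psi\circ\gamma$ be differentiable at $s_0$. Write $|\gamma'(s_0)|=v\in(0,1]$ and $(\psi\circ\gamma)'(s_0)=v\sigma$, so that $|\sigma|\le1$. Apply Lemma 8(b) to the discs of radius $r$ about $\gamma(s_0)$. Here $s_\pm=s_0\pm r/v+o(r)$, so
$$\Theta(\gamma(s_0))\ge\frac{(1-v\sigma)^2}v\ge(1-\sigma)^2.\tag{4.8}$$

(ii) Consider closed sets of parameters that contain both endpoints and such that $\gamma$ takes equal values at the two ends of each complementary interval. This family is stable under decreasing intersections, so it has a minimal element. Freeze $\gamma$ on the complementary intervals of that element. The resulting curve still satisfies (4.5). By minimality it is constant between any two times at which it takes the same value. Parametrizing it by length gives an arc.

(iii) By (4.7), arcs have uniformly bounded length. So a subsequence of any sequence of arcs $\gamma_j$ converges uniformly to a $1$-Lipschitz curve $\gamma$. For $s<s'$, (4.6) gives
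$$\mu(\gamma([s,s']))\ge\limsup_j\mu(\gamma_j([s,s']))\ge J\big(s'-s,\ \psi(\gamma(s'))-\psi(\gamma(s))\big).$$
At points of differentiability this implies (4.8) again. Thus $\gamma$ is a characteristic. $\square$

**Proof of Theorem 1.** At a.e. $x\in\Omega\setminus\Sigma$, the function $\psi$ is differentiable and $\mu(\overline{B_r}(x))=o(r)$. By Lemmas 8(a) and 10 there is an arc in $\overline{B_r}(x)$ from $x$ to a point $y\in\partial B_r(x)$. By (4.6), $J(r,\psi(y)-\psi(x))=o(r)$. Hence $\psi(y)-\psi(x)=r-o(r)$, and so $|\nabla\psi(x)|=1$. Consequently
$$\frac1h\int_{\boldsymbol\Omega_h}|\mathbf m_h-(m,0)|^2=2\int_\Omega(1-\bar m_h\cdot m)\to0.\qquad\square$$

We next determine where characteristics can end. They need not run into a vortex, since they may wind around it forever.

For a compact set $K$, let $\widehat K$ be the complement of the unbounded component of $\mathbb R^2\setminus K$. If $\Sigma=\{p\}$, a *core* is a compact connected set $K\subset\overline\Omega$ such that $p\in\widehat K$ and $y\rightsquigarrow y'$ for all $y,y'\in K$. For example, $\{p\}$ is a core.

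**Lemma 11.** *(i) If $\Sigma=\emptyset$, then $M\ge2\rho$, and $x\rightsquigarrow\partial\Omega$ for every $x\in\Omega$.*

*(ii) If $\Sigma=\{p\}$, then for every $x\in\overline\Omega$, either $x\rightsquigarrow\partial\Omega$ or $x\rightsquigarrow K$ for some core $K$. The same holds with the arrows reversed.*

**Proof.** Follow a limit orbit forward from $x\in\Omega\setminus\Sigma$. If it accumulates on $\partial\Omega\cup\Sigma$, then $x\rightsquigarrow\partial\Omega\cup\Sigma$ by Lemma 10(iii).

Otherwise it exists for all positive times, and its $\omega$-limit set $K$ is compact and connected in $\Omega\setminus\Sigma$. By closedness, $x\rightsquigarrow K$, and $y\rightsquigarrow y'$ for all $y,y'\in K$. If $\widehat K$ missed $\Sigma$, it would lie in a Jordan domain with closure in $\Omega\setminus\Sigma$. This contradicts Lemma 8(a). We have proved (ii) and the second claim of (i).

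For the first claim, apply Lemma 8(b) with $G=\Omega$ to a limit orbit through a point where $d=\rho$. Then $s_+-s_-\ge2r\rho$, and $\psi(\gamma(s_\pm))\to0$ as $r\uparrow1$. $\square$

## 5 Construction of wall patterns. Proof of Theorem 3

We construct $\mathbf m_h=(m_h,m_{h,3})$ independent of $x_3$. Set
$$R=\Lambda^{-3},\qquad b=\Lambda^{-4},\qquad r_0=|\log h|^{-3}.$$
Fix $\epsilon>0$. Constants may depend on $\epsilon$ and on the pattern.

**Walls.** For each wall $e$ choose a Lipschitz function $\Phi_e$ on $\mathbb R$, equal to $0$ on $(-\infty,0]$ and to $\theta_e$ on $[1,\infty)$, with
$$\int_0^1|(\cos\Phi_e)'|^2\le(1-\cos\theta_e)^2+\epsilon.$$
To get it, make $\cos\Phi_e$ affine on $[0,1]$, and then replace $\Phi_e$ by a linear function on a short initial interval.

Let $(s,y)$ be the coordinates along $\tau$ and $\tau^\perp$, with $y=0$ on $e$. In the strip $|y|<b$, replace the angles $\pm\theta_e$ between $\nabla\psi$ and $\tau$ by
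$$\pm\Phi_e\Big(\frac{\log(|y|/\delta)}{\log(b/\delta)}\Big).$$
Outside the discs of radius $R$ about the vertices, these strips are mutually disjoint and avoid $\partial\Omega$. There we let $m_h$ be the modified gradient, rotated by $\pi/2$. In a strip,
$$\nabla\cdot m_h=g_e'(y),\qquad g_e=\cos\Phi_e-\cos\theta_e,$$
and $m_h$ is constant on each remaining piece.

**Vertices.** Use polar coordinates $(r,\alpha)$ about a vertex. On $\{r=R\}\cap\Omega$, the phase $\phi(\alpha)$ of $m_h$ has bounded variation, and $|\phi'|\le CR/\delta$. Let $\phi_0(\alpha)$ be the affine function with the same values at the ends of the angular interval. Interpolate linearly in $r$ between $\phi$ at $r=R$ and $\phi_0$ at $r=R/2$, and use the phase $\phi_0$ for $r<R/2$.

At a vertex of degree $0$, the phase $\phi_0$ is constant. At a vertex of degree $1$, we set
$$\mathbf m_h=\Big(\sin\frac{\pi r}{2\eta}\,e^{i\phi_0},\ \cos\frac{\pi r}{2\eta}\Big)\qquad\text{for }r<\eta.$$
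At a boundary vertex we use the phase $r\phi_0/r_0$ for $r<r_0$.

The resulting map is Lipschitz, and $\mathbf m_h\to\nabla^\perp\psi$. It is tangent to $\partial\Omega$ except on finitely many segments of length $r_0$.

**Exchange energy.** The strips, the annuli and the inner discs contribute, in this order,
$$\int_\Omega|\nabla\mathbf m_h|^2\le\frac C{\delta\Lambda^2}+\frac{CR}\delta+\big(2\pi N|\log\eta|+C\log|\log h|\big).$$
By (1.2), $\varkappa_h(\mathbb R^2)\le N\lambda_h+o(1)$.

**Stray field energy.** The norm $\|\boldsymbol\nabla U_h\|_2$ is subadditive in the magnetic charge, so we may discard contributions of energy $o(h^2/\Lambda)$. The component $m_{h,3}$ contributes at most $Ch\eta^2=Ch^2\delta$. The charges on the lateral boundary are bounded and lie on rectangles of size $r_0\times h$, so they contribute at most $Ch^2r_0|\log h|$. Both terms are negligible.

What remains is the volume charge $\sigma=(\nabla\cdot m_h)\mathbb 1_\Omega$. By Minkowski's inequality in $x_3$, its energy is at most $h^2\|\sigma\|_*^2$, where
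$$\|\sigma\|_*^2=\frac1{4\pi}\iint\frac{\sigma(x)\sigma(x')}{|x-x'|}\,dx\,dx'=\frac12\|\sigma\|_{\dot H^{-1/2}}^2 .$$

Let $\chi_e(s)$ be a cut-off along $e$, with slope at most $1/R$. It vanishes within distance $R$ of the ends and equals $1$ beyond distance $2R$. Split $\sigma=\sigma_1+\sigma_2+\sigma_3$, where
$$\sigma_1=\nabla\cdot\sum_e\chi_e(s)g_e(y)\,\tau^\perp$$
and $\sigma_3$ is the part of $\sigma$ in the discs $\{r<R/2\}$.

Since $|\sigma_3|\le C/r$, the Hardy–Littlewood–Sobolev inequality gives $\|\sigma_3\|_*^2\le C\|\sigma_3\|_{4/3}^2\le CR$.

The part $\sigma_2$ is supported within distance $3R$ of the vertices. It satisfies $|\sigma_2|\le C/\delta$, and its mass in any disc is at most $C$ times the radius. Its Coulomb potential is therefore at most $C\Lambda$, and $\|\sigma_2\|_*^2\le CR\Lambda$. So $\sigma_2$ and $\sigma_3$ are negligible.

Finally, $2\|\sigma_1\|_*^2$ is bounded by the Dirichlet integral in $\{x_3>0\}$ of any extension of $\sum_e\chi_eg_e\tau^\perp$. We use the extension $\sum_e\chi_e(s)\,g_e\big(\sqrt{y^2+x_3^2}\big)\tau^\perp$, whose terms have disjoint supports. This gives
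$$\|\sigma_1\|_*^2\le\frac\pi{2\log(b/\delta)}\sum_e|e|\int_0^1|(\cos\Phi_e)'|^2+\frac{Cb^2}R.$$
Since $\log(b/\delta)=(1-o(1))\Lambda$, we obtain $\limsup\mu_h(\mathbb R^2)\le\mathcal W+\epsilon\sum_e|e|$. A diagonal argument in $\epsilon$ completes the proof. $\square$

## 6 The Landau state. Proof of Theorem 4

Let $\Omega$ be as in Theorem 4, and write $W=W_\Omega$. Set
$$\beta=\frac\pi n,\qquad c=\cos\beta,\qquad a=1-c,\qquad w=\sin^2\beta=a(2-a).$$
The corners $P_i$ satisfy $|P_i|=1/c$, and the sides have length $2\tan\beta$. The ridges are the spokes $S_i=[P_i,0]$, with directions $\tau_i=-P_i/|P_i|$ and $\theta_e=\beta$. Thus $W=na^2/c$.

The quotient
$$\frac{2W}{\tan\beta}=2\pi\,\frac{1-\cos\beta}\beta\,\tan\frac\beta2$$
is increasing on $(0,\pi/4]$, and equals $12\sqrt2-16<1$ at $\beta=\pi/4$. Hence
$$2W<\tan\beta\le1,\qquad\text{and also}\qquad w<c.\tag{6.1}$$

We need one elementary inequality. If $I\subset\{1,\dots,n\}$ has $k\ge1$ elements, then
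$$w\Big|\sum_{i\in I}\tau_i\Big|\le ka(2-ka),\qquad\text{with strict inequality if }k\ge2.\tag{6.2}$$
Indeed, the left side is largest for consecutive indices, where it equals $\sin\beta\sin k\beta$. The difference $ka(2-ka)-\sin\beta\sin k\beta$ vanishes at $k=0$ and $k=1$. For $1\le k\le n-1$, its second difference in $k$ is $2a(\sin\beta\sin k\beta-a)\ge2a(w-a)>0$.

The main step is the optimality of the Landau pattern among all states with one vortex.

**Proposition 12.** *In the setting of Sections 3 and 4, suppose that $\Sigma=\{p\}$ and $M\le W$. Then $M=W$, $p=0$, $\psi=\pm d$ and $\mu=a^2\mathcal H^1\llcorner S$.*

**Proof.** We would like to join every corner to the vortex by a characteristic. But characteristics may leave through the edge, since boundary vortices are free in our regime. We must therefore keep track of the closed set
$$\mathcal B=\{x\in\overline\Omega:\ \partial\Omega\rightsquigarrow x\rightsquigarrow\partial\Omega\}.$$

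If $x\in\mathcal B$, then by (4.7) the lengths of any arc from $\partial\Omega$ to $x$ and any arc from $x$ to $\partial\Omega$ satisfy
$$L_-+L_+\le2M.\tag{6.3}$$
In particular $d\le M<\frac12$ on $\mathcal B$, so $0\notin\mathcal B$. In the same way, every core has diameter at most $M$.

*Step 1: the outermost core.* By Lemma 10(iii), the family of cores is compact in the Hausdorff distance. Choose a core that maximizes the largest distance from $p$, and a point $q$ in it. Enlarge it to
$$K=\{y:\ q\rightsquigarrow y\rightsquigarrow q\},$$
which is again a core.

Every core $K'$ lies in $\widehat K$. If $K'$ meets $K$, then $K'\subset K$. If it is disjoint from $K$ and not contained in $\widehat K$, then the connected set $\widehat K\ni p$ lies in a bounded component of $\mathbb R^2\setminus K'$. This contradicts maximality.

A curve joining a point outside $\widehat K$ to $\widehat K$ must meet $K$. So Lemma 11(ii) gives, for $x\in\overline\Omega\setminus\widehat K$,
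$$\big(x\rightsquigarrow q\ \text{ or }\ x\rightsquigarrow\partial\Omega\big)\qquad\text{and}\qquad\big(q\rightsquigarrow x\ \text{ or }\ \partial\Omega\rightsquigarrow x\big).\tag{6.4}$$

We claim that $q\notin\mathcal B$. Otherwise $K\subset\mathcal B$. Then $K$ has distance more than $\frac12$ from $0$ and diameter less than $\frac12$, so $0\notin\widehat K$. Now (6.4) gives $0\in\mathcal B$, which is false.

After changing the sign of $\mathbf m_h$ if necessary, we may thus assume that $q\not\rightsquigarrow\partial\Omega$. Then $\widehat K\subset\Omega$. Let $\mathcal A=\{x:x\rightsquigarrow q\}$, which is a closed set. By (6.4),
$$\overline\Omega\setminus(\widehat K\cup\mathcal A)\subset\mathcal B.$$

Going along $S_i$ from $P_i$ to $0$, let $x_i$ be the first point of $\widehat K\cup\mathcal A$. It exists because $0\notin\mathcal B$. Since $\partial\widehat K\subset K\subset\mathcal A$, we have $x_i\in\mathcal A$. All earlier points of $S_i$ lie in $\mathcal B\setminus\mathcal A$. Hence $x_i\in\mathcal B$; this is trivially true if $x_i=P_i$.

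*Step 2: different corners do not communicate.* Let $x\in S_i\cap\mathcal B$, and let $y\in\partial\Omega$ satisfy $y\rightsquigarrow x$ or $x\rightsquigarrow y$. We claim that
$$|y-P_i|<\tan\beta.\tag{6.5}$$
By (6.3), $|x-y|+d(x)\le2M$. Since $|x-P_i|=d(x)/c$, we get $|y-P_i|\le2M/c<2\tan\beta$. So $y$ lies on a side containing $P_i$. The projection of $x$ on this side has distance $d(x)\tan\beta\le d(x)$ from $P_i$. Therefore $|y-P_i|\le|y-x|+d(x)\le2M$, and (6.5) follows from (6.1).

No boundary point satisfies (6.5) for two different values of $i$.

*Step 3: a family of disjoint arcs.* For each $i$ we choose three arcs.

- Let $\sigma_i$ be an arc from $\partial\Omega$ to $x_i$.
- Take an arc from $x_i$ to $q$. Let $z_i$ be its last point on $\sigma_i$, and let $\gamma_i$ be its part from $z_i$ to $q$.
- Given $\epsilon>0$, take $x_i'\in S_i\cap(\mathcal B\setminus\mathcal A)$ with $|x_i'-x_i|\le\epsilon$. Let $\sigma_i'$ be an arc from $x_i'$ to $\partial\Omega$.

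If $x_i=P_i$, we instead let $x_i'=P_i$ and take both $\sigma_i$ and $\sigma_i'$ to be this point.

The arcs $\sigma_i$ and $\gamma_i$ lie in $\mathcal A$, whereas a nontrivial $\sigma_i'$ avoids $\mathcal A$. Let $j\neq i$. If $\sigma_j$ or $\gamma_j$ met $\sigma_i$, the starting point of $\sigma_j$ would lead to both $x_j$ and $x_i$. This is excluded by Step 2. For the same reason $\sigma_i'\cap\sigma_j'=\emptyset$. So, up to finitely many points, the arcs $\sigma_i$, the arcs $\sigma_i'$ and the set $\bigcup_j\gamma_j$ are mutually disjoint.

*Step 4: the cost near the corners.* Define
$$V_i(x)=w\,\tau_i\cdot(x-P_i)-2a\,\psi(x),\qquad L_i=|z_i-x_i|+d(x_i).$$
Apply (4.6) and (4.1) with $k=1+a$ to the part of $\sigma_i$ before $z_i$. Its cost is at least $-2(1+a)\psi(z_i)$. With $k=1$, the rest of $\sigma_i$ and the arc $\sigma_i'$ together cost at least $L_i+2\psi(z_i)-3\epsilon$.

Since $|z_i-P_i|\le L_i/c$, the total cost of $\sigma_i$ and $\sigma_i'$ is at least
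$$L_i-2a\psi(z_i)-3\epsilon\ \ge\ V_i(z_i)+\Big(1-\frac wc\Big)L_i-3\epsilon.\tag{6.6}$$

*Step 5: the cost of the tree.* Successively for $j=2,\dots,n$, stop $\gamma_j$ when it first meets one of the earlier (stopped) arcs. We obtain a finite tree of arcs directed towards $q$. It contains a directed path from each $z_i$ to $q$.

Consider an edge of the tree, of length $L$, from $x$ to $y$. Suppose it is used by the paths with indices in a set $I$ of $k$ elements. By (4.6), (4.1) and (6.2), its cost is at least
$$ka(2-ka)L-2ka\big(\psi(y)-\psi(x)\big)\ \ge\ \sum_{i\in I}\big(V_i(y)-V_i(x)\big).\tag{6.7}$$
Summing over the edges, the tree costs at least $\sum_i\big(V_i(q)-V_i(z_i)\big)$.

Add (6.6) and let $\epsilon\to0$. Using $\sum_i\tau_i=0$ and $w/c-2a=a^2/c$, we arrive at
$$M\ge W+2na\big(1-\psi(q)\big)+\Big(1-\frac wc\Big)\sum_iL_i.$$

*Step 6: equality.* We have $\psi\le d\le1$, $w<c$ and $M\le W$. It follows that $M=W$, $\psi(q)=1$ and $L_i=0$ for all $i$. Thus $q=0$ and $z_i=P_i$, and equality holds in all estimates on the tree.

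By the strict inequality in (6.2), no edge of positive length is shared by two paths. By (6.7), the $i$-th path is then the spoke $S_i$. Equality in (4.1) and (4.6) gives $\partial_{\tau_i}\psi=c$ and $\mu=a^2\mathcal H^1$ on $S_i$. These spokes carry the whole mass $M$.

So $\psi=d$ on $S\cup\partial\Omega$. Every point of $\Omega$ lies on a segment from $\partial\Omega$ to $S$ along which $d$ has slope $1$. Since $\psi$ is $1$-Lipschitz, $\psi=d$ everywhere.

Finally, suppose that $K$ has two distinct points. One of the two arcs joining them has $\psi(y)\le\psi(x)$, so it costs at least its length. This is impossible because $\mu\le a^2\mathcal H^1$ and $a<1$. Hence $K=\{0\}$ and $p=0$. $\square$

**Proof of Theorem 4.** (i) Theorem 3 gives $\limsup\min E_h\le\lambda+W$. Consider any sequence with $\limsup E_h(\mathbf m_h)\le\lambda+W$, and extract a subsequence as in Section 3. By (3.3),
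$$\lambda\,\#\Sigma+M\le\lambda+W.$$
The case $\#\Sigma\ge2$ is excluded by $\lambda>W$. The case $\Sigma=\emptyset$ is excluded by Lemma 11(i) and $\lambda+W<2$.

So $\#\Sigma=1$ and $M\le W$, and Proposition 12 applies. It follows that $E_h(\mathbf m_h)\to\lambda+W$ and that $\varkappa$ is the point mass $\lambda$ at $0$. Strong convergence follows as in Theorem 1. The limits do not depend on the subsequence except for the sign, which we fix by requiring $\int_\Omega\pm\bar m_h\cdot\nabla^\perp d\ge0$.

(ii) The vortex-free pattern gives $\limsup\min E_h\le W+4$. By Proposition 12, $\#\Sigma=1$ would cost at least $\lambda+W>W+4$. The case $\#\Sigma\ge2$ would cost at least $2\lambda>8$. Hence $\Sigma=\emptyset$, and Lemma 7 concludes the proof. $\square$

## 7 Instability of junctions. Proof of Theorem 5

Now $\Omega$ is any convex polygon. We first compute the cost of van den Berg's pattern.

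**Proof of Theorem 5(i).** The bound is attained by Theorem 3, applied to the two versions of the pattern. For the lower bound we may assume that the energies are bounded and that $\psi=d$. We pass to a subsequence that realizes the lower limit. We claim that on every ridge $e$,
$$\Theta\ge(1-\cos\theta_e)^2\qquad\mathcal H^1\text{-a.e.}\tag{7.1}$$

By [AFP, Theorem 2.56], for $\mathcal H^1$-a.e. $x\in e$ we have $\mu(\overline{B_r}(x)\setminus e)=o(r)$. Fix such a point $x\notin\Sigma$ in the interior of $e$. For small $r$, take an arc in $\overline{B_r}(x)$ from $x$ to $\partial B_r(x)$.

Each excursion of this arc away from $e$ starts on $e$. Along it, $d$ therefore increases by at most $\cos\theta_e$ times its length. By (4.6), the excursion costs at least $(1-\cos\theta_e)^2$ times its length. So the excursions have total length $o(r)$.

Hence the arc covers a subset of $e$ of length at least $r-o(r)$. On this subset $\partial_sd=\pm\cos\theta_e$ a.e., so (7.1) holds there by (4.5). Thus the set on which (7.1) holds has lower density at least $\frac12$ at a.e. point of $e$. The Lebesgue density theorem proves the claim.

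It follows that $M\ge W_\Omega$. If $\Sigma\ne\emptyset$, then (3.3) gives the lower bound $W_\Omega+\lambda$.

If $\Sigma=\emptyset$, Lemma 11(i) provides an arc from a point where $d=\rho$ to $\partial\Omega$. Let $\sigma^-$ be the negative part of $\sigma=\partial_sd$ along it. Its integral is at least $\rho$. At a.e. point of the arc that lies on a ridge, (4.5) and (7.1) give
$$\Theta\ge(1-\cos\theta_e)^2+4\sigma^-.$$
At a.e. other point of the arc, $\Theta\ge(1-\sigma)^2\ge4\sigma^-$. Hence $M\ge W_\Omega+4\rho$. $\square$

The competitor is obtained by lowering the graph of $d$ near one junction. The eikonal equation does not allow this without new walls, but these can be made weak enough to be negligible.

**Lemma 13.** *Give the ridges any orientation. Let $\mathcal W$ be the resulting wall energy, and set $a_e=1-\partial_\tau d$. Let $x_*$ be a junction. For small $\epsilon>0$ there is a wall pattern with the same nonzero degrees and with wall energy*
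$$\mathcal W+2\epsilon\Big(\sum_{e\text{ entering }x_*}a_e-\sum_{e\text{ leaving }x_*}a_e\Big)+O(\epsilon^{3/2}).$$

**Proof.** Fix a small $r>0$, independent of $\epsilon$. We construct $\psi$ so that
$$\psi=d-\epsilon\Big(1-\frac{|x-x_*|}r\Big)_+\quad\text{on all ridges.}\tag{7.2}$$
We work separately in each face $F$ of the pattern that has $x_*$ as a vertex. On the other faces we keep $\psi=d$.

Choose coordinates with origin $x_*$ in which $d-d(x_*)=x_2$ on $F$. Below we omit the constant $d(x_*)$. The face $F$ lies between a horizontal side of $\Omega$ and a concave polygonal graph. Two ridges leave the origin along this graph, in directions $\tau_\pm$ whose first components are $\pm s_\pm$, with $s_\pm>0$.

For small $r$, the strip $|x_1|\le2r$ meets $\partial F$ only in the horizontal side and these two ridges. We may also fix $y_1<y_2<0$ such that $[-2r,2r]\times[y_1,y_2]$ lies in the interior of $F$.

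*Step 1: matching the ridges.* Let $\xi_\pm$ be the unit vectors near $e_2$ with $\xi_\pm\cdot\tau_\pm=e_2\cdot\tau_\pm+\epsilon/r$. Then
$$\xi_\pm=\Big(\pm\frac\epsilon{rs_\pm},\,1\Big)+O(\epsilon^2).$$
Put
$$\psi_*=\min\big\{x_2,\ \max\{\xi_+\cdot x,\ \xi_-\cdot x\}-\epsilon\big\}.$$
This function solves the eikonal equation and satisfies (7.2). On $F$ we have $x_2-2\epsilon\le\psi_*\le x_2$, and $\psi_*=x_2$ where $|x_1|\ge2r$. However, $\psi_*$ does not vanish on the side of $\Omega$.

*Step 2: a layer of weak walls.* Let $\vartheta=K\sqrt\epsilon$, and consider the sawtooth function
$$Y=x_2-(1-\cos\vartheta)(x_2-y_1)+\sin\vartheta\,\operatorname{dist}(x_1,\sqrt\epsilon\,\mathbb Z).$$
It satisfies $|\nabla Y|=1$, and $Y\ge x_2$ for $x_2\le y_1$. If $K$ is a large fixed constant, then for $x_2\ge y_2$ and small $\epsilon$,
$$Y-x_2\le-\tfrac13K^2\epsilon\,(y_2-y_1)+K\epsilon\le-2\epsilon.$$
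Define
$$\psi=\max\{\psi_*,\ \min\{x_2,Y\}\}\qquad\text{on }F.$$
Then $\psi=x_2$ where $x_2\le y_1$ or $|x_1|\ge2r$, and $\psi=\psi_*$ where $x_2\ge y_2$. So the functions constructed on the different faces fit together. They give a piecewise affine solution of the eikonal equation that vanishes on $\partial\Omega$ and satisfies (7.2).

*Step 3: energy and degrees.* All gradients in $F$ are within $O(\sqrt\epsilon)$ of $e_2$. Orient the new walls upwards, so that they have $\theta_e=O(\sqrt\epsilon)$.

There are $O(\epsilon^{-1/2})$ vertical strips on which $Y$ is affine. In each of them, $\psi$ is built from four affine functions. So the new walls have total length $O(\epsilon^{-1/2})$, and their energy is $O(\epsilon^{3/2})$.

The old ridges keep their orientation. By (7.2), $a_e$ changes over a length $r$, by $+\epsilon/r$ on entering ridges and by $-\epsilon/r$ on leaving ridges. This gives the stated first-order term.

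At each vertex the total turning changes by $O(\sqrt\epsilon)$. Since degrees are integers, they do not change, and new vertices have degree $0$. $\square$

**Proof of Theorem 5(ii).** Let $\theta_e\in(0,\pi/2]$ denote the angles for the orientation towards $p$.

First take the vortex-free pattern and $x_*=p$. One ridge leaves $p$, with $a_e=2-(1-\cos\theta_e)$, and the others enter. The bracket in Lemma 13 is therefore
$$\sum_{e\text{ at }p}(1-\cos\theta_e)-2.$$
This is negative. Indeed, $1-\cos\theta\le2\theta/\pi$ on $(0,\pi/2]$, with equality only at $\pi/2$, and at least three angles at $p$ add up to $\pi$. For a small fixed $\epsilon$, Theorem 3 gives $\limsup\min E_h\le W_\Omega+4\rho-c_0$.

Now suppose that $\Omega$ is not tangential. Take the pattern with a vortex at $p$, and a junction $x_*\ne p$. By (1.4), the bracket in Lemma 13 is
$$\sum_{e\text{ entering}}(1-\cos\theta_e)-\Big(1-\cos\sum_{e\text{ entering}}\theta_e\Big).$$
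This is negative too, because at least two ridges enter and $1-\cos$ is strictly convex on $[0,\pi/2]$. After decreasing $c_0$, Theorem 3 gives $\limsup\min E_h\le W_\Omega+\lambda-c_0$.

The last assertion of Theorem 5 follows by comparing these bounds with (i). $\square$
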